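\documentclass[12pt]{amsart}

\usepackage[colorlinks=true]{hyperref}
\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\mathbf{1}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\newcommand{\Act}{\mathrm{Act}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\Free}{\mathrm{Free}}
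\newcommand{\GT}{\mathrm{GT}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\LM}{\mathrm{LM}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Swiss-cheese automorphisms and the Cerf lemma]{Automorphisms of the Swiss-cheese operad and the Cerf lemma for little discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of homotopy automorphisms of the $n$-dimensional Swiss-cheese operad is equivalent to that of the little discs operad $\bE_{n-1}$, integrally and after any homological localization. We also prove the Cerf lemma for little discs on the level of spaces: for $n\geq 3$ the space of self-maps of $\bE_n$ under $\bE_{n-1}$ consists of two contractible components, those of the identity and of the reflection. This is an integral form of the algebraic Cerf lemma of Turchin and Willwacher. Both results come from computations of centers. The second one uses the fact that manifold calculus recovers the complement of a hyperplane, although no connectivity estimates are available in codimension one.
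\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

This paper is about the symmetries of little discs operads in codimension one. Let $\bE_n$ be the operad of little $n$-discs and $\SC_n$ the Swiss-cheese operad of discs and half-discs in a half-space, both with nullary operations. All mapping spaces are derived. We answer the following two questions:
\begin{itemize}
\item What are the homotopy automorphisms of $\SC_n$ and of its rationalization?
\item How much of an automorphism of $\bE_n$ is remembered by its restriction to $\bE_{n-1}$?
\end{itemize}

\subsection*{Classical setting}

For smooth manifolds the corresponding questions are settled by the uniqueness of collars. The space of boundary-preserving self-embeddings of $\R^{n-1}\times[0,\infty)$ is equivalent to the space of self-embeddings of $\R^{n-1}$. The space of self-embeddings of $\R^n$ fixing $\R^{n-1}$ pointwise is equivalent to $\rO(1)$. A closely related statement is Cerf's lemma \cite{Ce}
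\[\mathrm{Diff}_\partial(D^n)\simeq\Omega\Emb_\partial(D^{n-1},D^n).\]
The proofs use that a hypersurface has two sides and that one can push things away from it. A morphism of operads does not come with a hypersurface, so these arguments do not apply to it.

\subsection*{The Swiss-cheese operad}

The automorphisms of $\bE_2$ and of its rational and profinite completions were computed by Fresse \cite{Fr} and Horel \cite{Ho}. Those of the rationalization of $\bE_n$ were expressed through graph complexes by Fresse, Turchin and Willwacher \cite{FTW}. The rational computations start from the formality of $\bE_n$. The Swiss-cheese operad of Voronov \cite{Vo} and Kontsevich \cite{Ko} is not formal by a theorem of Livernet \cite{Li}, and its models due to Willwacher \cite{Wi} and Idrissi \cite{Id} involve configuration space integrals or a Drinfeld associator. To our knowledge its automorphisms have not been determined.

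Our first main result (Theorem \ref{thm:SCmaps} and Corollary \ref{cor:SCaut}) does not require a model.

\begin{theorem}
Let $m,n\geq 2$ and let $L$ be the identity, a homological localization or a Bousfield--Kan completion. Restriction to the boundary identifies the space of color-preserving morphisms $\SC_m\rightarrow L\SC_n$ with $\Map(\bE_{m-1},L\bE_{n-1})$. In the first two cases
\[\Aut(L\SC_n)\simeq\Aut(L\bE_{n-1}).\]
\end{theorem}

For instance, $\Aut(\SC_3)\simeq\rO(2)$. Rationally, the only symmetries of $\SC_2$ are the identity and the reflection, while every element of the Grothendieck--Teichm\"uller group extends from $\bE_2$ to $\SC_3$.

\subsection*{The Cerf lemma}

Turchin and Willwacher \cite{TW} computed the real deformation complex of the inclusion $\bE_{n-1}\rightarrow\bE_n$ and matched it with the deformation complex of $\bE_n$. They called this the algebraic Cerf lemma; see \cite{FTW} for the corresponding spaces of maps into the rationalization of $\bE_n$. These results rely on graph complexes and are confined to characteristic zero. Our second main result (Theorem \ref{thm:cerf}) concerns the operads themselves.

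\begin{theorem}
Let $n\geq 3$. The fiber of the restriction map
\[\Map(\bE_n,\bE_n)\longrightarrow\Map(\bE_{n-1},\bE_n)\]
over the standard inclusion is equivalent to $\rO(1)$. Consequently, $\Aut(\bE_n)/\rO(1)$ is a union of components of $\Map(\bE_{n-1},\bE_n)$.
\end{theorem}

\subsection*{Centers and complements}

Let us describe the method. Kontsevich \cite{Ko} proposed that a Swiss-cheese algebra is an $\bE_{n-1}$-algebra together with a morphism from an $\bE_n$-algebra to its center. Versions of this were proved in \cite{DTT} and \cite{Th}, and we use the general theory of centers due to Lurie \cite{Lu}. We regard a morphism of operads $\bE_{n-1}\rightarrow\cT$ as an algebra in the symmetric monoidal envelope of $\cT$ and look for its center among lists of colors. If $\cT=\SC_n$, the center is a single closed color, and this forces the extension to $\SC_n$ to be unique. If $\cT=\bE_n$, we show that the center is a list of two colors, one for each side of the hyperplane.

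The second computation reduces to the statement that the configuration space of $\R^n\setminus\R^{n-1}$ is the limit of the configuration spaces of the complements of finitely many discs in $\R^{n-1}$ (Theorem \ref{thm:complement}). Statements of this kind were proved by Tillmann and Weiss \cite{TiW} in codimension at least three. In codimension one all terms of the limit are simply connected while the limit is disconnected. We prove the dual statement for cochains and return to spaces using the theorems of Sullivan and Mandell.

\section{Basic definitions}

\subsection{Operads}

An operad is a colored $\infty$-operad, and we follow the conventions of \cite{Lu}. Limits, colimits and fibers are understood in the homotopical sense, and $\cS$ is the $\infty$-category of spaces. An operad is \emph{unital} if its spaces of nullary operations are contractible. We denote by $\LM$ the operad whose algebras are pairs of an associative algebra and a left module. We use the additivity equivalence $\bE_{n-1}\otimes\bE_1\simeq\bE_n$, which restricts to the standard inclusion on $\bE_{n-1}$ \cite[Theorem 5.1.2.2]{Lu}.

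Let $\Env(\cT)$ be the symmetric monoidal envelope of an operad $\cT$. Its objects are finite lists of colors, and $\cT$ is the full suboperad on the lists of length one. If $\cT$ is unital, the unit $\bu\in\Env(\cT)$ is initial. We equip $\infty$-categories of presheaves $\PSh(-)$ with the Day convolution.

If $\cC$ is symmetric monoidal, then so is $\Alg_\cO(\cC)$, and
\[\Alg_{\cO\otimes\bE_1}(\cC)\simeq\Alg(\Alg_\cO(\cC)),\qquad \Alg_{\cO\otimes\LM}(\cC)\simeq\LMod(\Alg_\cO(\cC)).\]
If $\cO$ is unital, the unit of $\Alg_\cO(\cC)$ is initial.

\subsection{Centers}

Let $\cA\rightarrow\cM$ be a symmetric monoidal functor, where the unit of $\cA$ is initial. For $M\in\cM$ and $B\in\cA$ let
\[\Act_M(B)=\mathrm{fib}_{\id}\big(\Map_\cM(B\otimes M,M)\longrightarrow\Map_\cM(M,M)\big).\]
Denote by $\LMod_\cA(M)$ the $\infty$-category of algebras $B\in\Alg(\cA)$ equipped with a left action on $M$. A final object of $\LMod_\cA(M)$ is called a \emph{center of $M$ in $\cA$}. If $Z$ is a center, then $\LMod_\cA(M)\simeq\Alg(\cA)_{/Z}$. The following is \cite[Proposition 5.3.1.8]{Lu}.

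\begin{thm}
Suppose the presheaf $\Act_M$ on $\cA$ is representable. Then $M$ has a center in $\cA$. An object $B\in\LMod_\cA(M)$ is a center iff its action $B\otimes M\rightarrow M$ represents $\Act_M$.
\label{thm:lurie}
\end{thm}

\begin{lm}
The functor $\Alg(\cA)\rightarrow\LMod(\cA)$ given by $B\mapsto(B,B)$ is fully faithful. Its image consists of the pairs $(B,M)$ such that the composite $B\otimes\bu\rightarrow B\otimes M\rightarrow M$ is an equivalence.
\label{lm:regular}
\end{lm}
\begin{proof}
The fibers of $\Map((B,B),(B',M))\rightarrow\Map(B,B')$ are $\Map_\cA(\bu,M)\simeq\ast$. So the functor is left adjoint to the forgetful functor. The unit is an equivalence, and the counit is the composite in the statement.
\end{proof}

\section{Morphisms of Swiss-cheese operads}

In this section we prove an operadic version of the uniqueness of collars and apply it to $\SC_n$.

\subsection{Collars}

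Let $\cT$ be a unital operad with two full suboperads $\cQ$ and $\cP$, which play the role of the interior and the boundary.

\begin{defn}
A \emph{collar} of a color $x$ of $\cP$ is an object $\kappa\in\Env(\cQ)$ together with a morphism $\kappa\otimes x\rightarrow x$ in $\Env(\cT)$ such that the induced map
\[\Map(X,\kappa)\times\Map(Y,x)\longrightarrow\Map(X\otimes Y,x)\]
is an equivalence for all $X\in\Env(\cQ)$ and $Y\in\Env(\cP)$.
\label{def:collar}
\end{defn}

Fix a unital operad $\cO$ and set $\cA=\Alg_\cO(\Env(\cQ))$ and $\cM=\Alg_\cO(\Env(\cT))$.

\begin{prop}
Suppose every color of $\cP$ has a collar, and regard a morphism $M\colon\cO\rightarrow\cP$ as an object of $\cM$. Then $\Act_M$ is representable on $\cA$. A point of $\Act_M(B)$ represents it iff $B(i)\otimes M(i)\rightarrow M(i)$ is a collar for every color $i$ of $\cO$.
\label{prop:collarcenter}
\end{prop}
\begin{proof}
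The tensor product is a symmetric monoidal functor
\[\lambda\colon\Env(\cQ)\times\Env(\cP)\longrightarrow\Env(\cT).\]
It induces an adjunction $\lambda_!\dashv\lambda^*$ on presheaves with $\lambda_!$ symmetric monoidal. Hence it induces an adjunction on $\cO$-algebras, where both functors are computed color by color. A collar of $x$ is the same as a representation of the presheaf $\lambda^*x$ by an object $(\kappa,x)$. Therefore, $\lambda^*M$ takes representable values, i.e. it is a pair
\[(A,M')\in\cA\times\Alg_\cO(\Env(\cP)),\]
and the counit $A\otimes M'\rightarrow M$ gives an equivalence
\begin{equation}
\Map(B,A)\times\Map(N,M')\simeq\Map(B\otimes N,M)
\label{eq:adjunction}
\end{equation}
natural in $B\in\cA$ and $N\in\Alg_\cO(\Env(\cP))$.

Definition \ref{def:collar} for $X=\bu$ shows that $M'\rightarrow A\otimes M'\rightarrow M$ is an equivalence on every color. Use it to identify $M'$ with $M$. For $N=M$, restriction along $\bu\rightarrow B$ then corresponds under \eqref{eq:adjunction} to the projection onto the second factor. Thus $\Act_M(B)\simeq\Map(B,A)$, and the universal action is a collar on every color.

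Conversely, suppose the action classified by $B\rightarrow A$ is a collar on every color. Taking $Y=\bu$ in Definition \ref{def:collar}, we see that $\Map(X,B(i))\rightarrow\Map(X,A(i))$ is an equivalence for all $X$. So $B\rightarrow A$ is an equivalence.
\end{proof}

We say a morphism $\cO\otimes\LM\rightarrow\cT$ is \emph{collared} if it sends the algebra colors to $\cQ$, the module colors to $\cP$ and the action operations to collars.

\begin{thm}
Suppose every color of $\cP$ has a collar $\kappa$ which is a single color of $\cQ$. Then restriction to the module colors identifies the space of collared morphisms $\cO\otimes\LM\rightarrow\cT$ with $\Map(\cO,\cP)$.
\label{thm:collar}
\end{thm}
\begin{proof}
Morphisms $\cO\otimes\LM\rightarrow\cT$ are the objects $(B,M)\in\LMod(\cM)$ whose underlying objects are lists of length one. Any two collars of a color have equivalent underlying objects, so all of them have length one. By Proposition \ref{prop:collarcenter} and Theorem \ref{thm:lurie}, the fiber over $M\in\Map(\cO,\cP)$ is therefore the space of final objects of $\LMod_\cA(M)$, and this space is nonempty. Hence it is contractible.
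\end{proof}

\subsection{The Swiss-cheese operad}

Let $n\geq 2$. In this subsection we use the model of $\SC_n$ by little cubes. It has a closed color $c$ and an open color $o$. An operation with output $o$ is a configuration of cubes in $[0,1]^n$ in which the cubes of color $o$ rest on the face $x_n=0$. An operation with output $c$ has only inputs of color $c$. The full suboperad on $c$ is $\cQ=\bE_n$ and the full suboperad on $o$ is $\cP\simeq\bE_{n-1}$.

Passing to centers of cubes and of their bottom faces gives
\[\SC_n(c^{\otimes k}\otimes o^{\otimes l},o)\simeq\Conf_k(\R^n)\times\Conf_l(\R^{n-1}).\]
Thus the space of operations $c\otimes o\rightarrow o$ is contractible, and such an operation is a collar.

The following statement is well known (compare \cite{AFT}); we include the argument for completeness.

\begin{prop}
One has an equivalence $\bE_{n-1}\otimes\LM\simeq\SC_n$.
\label{prop:additivity}
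\end{prop}
\begin{proof}
Identify $\LM$ with the suboperad of $\SC_1$ in which every operation with output $o$ has exactly one input $o$. Products of cubes define a morphism $\bE_{n-1}\otimes\LM\rightarrow\SC_n$, which is the additivity equivalence on the closed color. For every presentably symmetric monoidal $\cC$ we get a functor
\[\Alg_{\SC_n}(\cC)\longrightarrow\LMod(\Alg_{\bE_{n-1}}(\cC))\]
of $\infty$-categories monadic over $\cC\times\cC$. Write $F_n$ for the free $\bE_n$-algebra functor. The free object on $(X,Y)$ on the right is $(F_nX,F_nX\otimes F_{n-1}Y)$. On the left it is
\[\Big(F_nX,\ \coprod_{k,l}\SC_n(c^{\otimes k}\otimes o^{\otimes l},o)\otimes_{S_k\times S_l}X^{\otimes k}\otimes Y^{\otimes l}\Big).\]
The comparison map is the identity on the first entry. On the second entry it is induced by the operation $c\otimes o\rightarrow o$, so it is an equivalence because this operation is a collar. Hence the functor is an equivalence for all $\cC$.

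It follows that $\bE_{n-1}\otimes\LM\rightarrow\SC_n$ induces an equivalence on $\PSh(\Env(-))$, so it is fully faithful. It is also surjective on colors.
\end{proof}

\subsection{Mapping spaces}

Let $L\colon\cS\rightarrow\cS$ be a functor which preserves finite products and the empty space. Examples are the identity, localization at a nonzero homology theory and the Bousfield--Kan completions \cite{BK}. Applying $L$ to all spaces of operations of $\cT$, we obtain an operad $L\cT$.

\begin{thm}
For $m,n\geq 2$ one has an equivalence of spaces
\[\Map(\SC_m,L\SC_n)\simeq\Map(\bE_{m-1},L\bE_{n-1})\sqcup\Map(\bE_m,L\bE_n)\sqcup\Map(\bE_m,L\bE_{n-1}).\]
The first summand consists of the color-preserving morphisms, and on it the equivalence is given by restriction to the open color.
\label{thm:SCmaps}
\end{thm}
\begin{proof}
There is an operation $c\rightarrow o$ and there is no operation $o\rightarrow c$. So a morphism sends $(c,o)$ to $(c,o)$, $(c,c)$ or $(o,o)$.

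Since $L$ preserves finite products, $L\SC_n$ is unital, its space of operations $c\otimes o\rightarrow o$ is contractible, and such an operation is a collar. So every color-preserving morphism is collared. The first summand is now given by Proposition \ref{prop:additivity} and Theorem \ref{thm:collar}.

In the other two cases the morphism lands in $\cT=L\bE_n$ or $\cT=L\bE_{n-1}$, where all unary operations are invertible. By Lemma \ref{lm:regular},
\[\Map(\bE_{m-1}\otimes\LM,\cT)\simeq\Map(\bE_{m-1}\otimes\bE_1,\cT)\simeq\Map(\bE_m,\cT).\qedhere\]
\end{proof}

\begin{cor}
Let $L$ be the identity or a homological localization. Then the restriction $\Aut(L\SC_n)\rightarrow\Aut(L\bE_{n-1})$ is an equivalence.
\label{cor:SCaut}
\end{cor}
\begin{proof}
A product-preserving localization of spaces induces a localization of operads with a fixed set of colors. So morphisms from $L\SC_n$ to $L\SC_n$ are the same as morphisms from $\SC_n$ to $L\SC_n$, and similarly for $\bE_{n-1}$. By Theorem \ref{thm:SCmaps}, restriction is an equivalence from the monoid of color-preserving endomorphisms of $L\SC_n$ to the monoid of endomorphisms of $L\bE_{n-1}$. Every automorphism preserves the colors, so it remains to pass to invertible elements.
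\end{proof}

Let us combine this with what is known about little discs. Write $\cT^\Q$ for the Bousfield--Kan rationalization.
\begin{itemize}
\item Since $\bE_1^\Q\simeq\bE_1$ is the discrete associative operad, the space of color-preserving morphisms $\SC_2\rightarrow\SC_2^\Q$ is $\rO(1)$. Likewise $\Aut(\SC_2)\simeq\rO(1)$.
\item By \cite{Ho} one has $\Aut(\bE_2)\simeq\rO(2)$, so $\Aut(\SC_3)\simeq\rO(2)$.
\item By \cite{Fr} the space $\GT(\Q)\ltimes\mathrm{SO}(2)^\Q$ is a union of components of $\Map(\bE_2,\bE_2^\Q)$. Hence it is a union of components of $\Map(\SC_3,\SC_3^\Q)$.
\item For $n\geq4$ all spaces of operations are empty or simply connected, so $\Aut(\SC_n^\Q)\simeq\Aut(\bE_{n-1}^\Q)$. The homotopy groups of this space are computed in \cite{FTW} in terms of Kontsevich's graph complex for dimension $n-1$.
\end{itemize}

\section{The complement of a hyperplane}

From now on $n\geq3$ and $d=n-1$. We consider $S^d=\R^d\cup\{\infty\}$ inside $S^n=\R^n\cup\{\infty\}$. The goal of this section is to reconstruct the configuration spaces of $S^n\setminus S^d$ from the complements of discs in $S^d$.

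\subsection{Discs in the hyperplane}

Let $\cU$ be the poset, ordered by inclusion, of open subsets
\[V=(S^d\setminus\overline{B}_0)\cup B_1\cup\dots\cup B_l\subset S^d,\qquad l\geq 0,\]
where the $B_i\subset\R^d$ are open round discs and $\overline{B}_1,\dots,\overline{B}_l$ are pairwise disjoint and contained in $B_0$. We write $[V]$ for the set $\{B_1,\dots,B_l\}$.

\begin{lm}
Let $T\subset S^d$ be finite. The poset $\{V\in\cU\mid T\subset V\}$ is weakly contractible. If $T$ is nonempty, so is $\{V\in\cU\mid T\cap V\neq\varnothing\}$.
\label{lm:posets}
\end{lm}
\begin{proof}
The first poset is cofiltered: a lower bound for finitely many of its elements is given by small discs around the points of $T\cup\{\infty\}$. The second one is the union of the upward closed subposets $\{V\mid t\in V\}$ for $t\in T$. Their nerves cover its nerve, and all their intersections are posets of the first kind.
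\end{proof}

In particular, $\cU$ is weakly contractible. Fix $k\geq0$ and set
\[Y(V)=\Conf_k(S^n\setminus\overline{V}),\qquad Y_\infty=\Conf_k(S^n\setminus S^d).\]
Then $Y$ is a diagram on $\cU^{\op}$ and $Y_\infty$ is a cone on it. The manifold $S^n\setminus\overline{V}$ is homeomorphic to $\R^n$ with finitely many points removed, and $S^n\setminus S^d\cong\R^n\sqcup\R^n$. As $n\geq3$, the spaces $Y(V)$ and $Y_\infty$ are equivalent to finite disjoint unions of simply connected finite complexes.

\subsection{Cochains}

We denote by $C^*(Y)$ the $\bE_\infty$-algebra of integral cochains on $Y$.

\begin{prop}
For every $r\geq0$ the morphism of complexes
\[\colim_{V\in\cU}C^*(Y(V)^r)\longrightarrow C^*(Y_\infty^r)\]
is an equivalence.
\label{prop:cochains}
\end{prop}
\begin{proof}
We begin by replacing the spaces with compact ones. Choose a tubular neighborhood $S^d\times(-2,2)\subset S^n$. For $V\in\cU$ or $V=S^d$ let
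\[K(V)=S^n\setminus(V\times(-1,1)).\]
This is a compact manifold with boundary. Its interior $K^\circ(V)$ is contained in $S^n\setminus\overline{V}$, and the inclusion is an isotopy equivalence.

Let $X$ be the $r$-th power of the Fulton--MacPherson compactification of $\Conf_k(S^n)$ and $p\colon X\rightarrow(S^n)^{kr}$ the projection. Set $X(V)=p^{-1}(K(V)^{kr})$. Consider the inclusions
\[\Conf_k(S^n\setminus\overline{V})^r\longleftarrow\Conf_k(K^\circ(V))^r\longrightarrow X(V),\]
which are natural in $V$. The first is a homotopy equivalence. So is the second: a smooth isotopy of $S^n$ pushing $K(V)$ into its interior acts on $X$ and deforms $X(V)$ into $p^{-1}(K^\circ(V)^{kr})$, which is a manifold with corners with interior $\Conf_k(K^\circ(V))^r$.

We may therefore replace $C^*(Y(V)^r)$ by $\mathrm{R}\Gamma(X,\Z_{X(V)})$, where $\Z_{X(V)}$ is the constant sheaf extended by zero. Since $X$ is compact and finite-dimensional, $\mathrm{R}\Gamma(X,-)$ preserves colimits. So it is enough to show that $\colim_V\Z_{X(V)}\rightarrow\Z_{X(S^d)}$ is an equivalence. Let $W(V)=X\setminus X(V)$. We have exact sequences
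\[0\longrightarrow\Z_{W(V)}\longrightarrow\Z_X\longrightarrow\Z_{X(V)}\longrightarrow0\]
and $\cU$ is weakly contractible, so we are reduced to the morphism
\[\colim_V\Z_{W(V)}\longrightarrow\Z_{W(S^d)}.\]

Let us compute its stalk at $\xi\in X$. Take those of the $kr$ points of $p(\xi)$ which lie in $S^d\times(-1,1)$, and let $T\subset S^d$ be the set of their projections. Then $\xi\in W(V)$ iff $T\cap V\neq\varnothing$. This condition is upward closed, so the stalk of the colimit is the complex of chains on the poset $\{V\mid T\cap V\neq\varnothing\}$. It vanishes if $T$ is empty, and by Lemma \ref{lm:posets} it maps isomorphically to $\Z$ otherwise. This is the stalk of $\Z_{W(S^d)}$.
\end{proof}

\subsection{From cochains to spaces}

\begin{prop}
Let $Y\colon I^{\op}\rightarrow\cS$ be a diagram with a cone $Y_\infty$, where all the spaces are finite disjoint unions of simply connected finite complexes. Suppose $\colim_iC^*(Y_i^r)\rightarrow C^*(Y_\infty^r)$ is an equivalence of complexes for every $r\geq0$. Then $Y_\infty\simeq\lim_iY_i$.
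\label{prop:detect}
\end{prop}
\begin{proof}
Let $\CAlg$ be the $\infty$-category of $\bE_\infty$-algebras over $\Z$. We claim that $A_\infty=C^*(Y_\infty)$ is the colimit of $A_i=C^*(Y_i)$ in $\CAlg$. Every algebra $A$ is naturally the realization of its bar resolution $\Sym^{\circ(\bullet+1)}A$, and the free algebra functor preserves colimits. So it suffices to show that $\colim_i\Sym^{\circ j}A_i\rightarrow\Sym^{\circ j}A_\infty$ is an equivalence of complexes for $j\geq0$. The functor $\Sym^{\circ j}$ has the form $A\mapsto\bigoplus_r(N_r\otimes A^{\otimes r})_{hS_r}$ for a symmetric sequence $N$. The claim thus follows from the assumption and the K\"unneth formula.

For a space $Y$ as in the statement and a commutative ring $R$ let
\[Y(R)=\Map_{\CAlg}(C^*(Y),R).\]
We have shown that $Y_\infty(R)\simeq\lim_iY_i(R)$ for every $R$.

Let $Y_p$ be the $p$-completion of $Y$ and $\widehat{Y}=\prod_pY_p$. The map $Y\rightarrow Y_p$ is an equivalence on cochains with coefficients in $\Z_p$, so evaluation at points gives a natural map $Y_p\rightarrow Y(\Z_p)$. Mandell's theorem \cite{Ma} states that the composite $Y_p\rightarrow Y(\overline{\bF}_p)$ is an equivalence if $Y$ is simply connected of finite type. Both sides preserve finite disjoint unions. Hence $\widehat{Y}_\infty\simeq\lim_i\widehat{Y}_i$.

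Let $\bA=\widehat{\Z}\otimes\Q$. Evaluation gives a square, natural in $Y$,
\[
\xymatrix{
Y \ar[r] \ar[d] & \widehat{Y} \ar[d] \\
Y(\Q) \ar[r] & Y(\bA).
}
\]
Three of its corners send our cone to a limit cone, so it remains to show that it is Cartesian.

If $Y$ is simply connected, this is the arithmetic square. Indeed, by \cite{Su} the bottom row is computed from the minimal model, and induction on the Postnikov tower identifies the square of homotopy groups with $\pi_*(Y)$ tensored with the square formed by $\Z$, $\widehat{\Z}$, $\Q$ and $\bA$. The sequence $0\rightarrow\Z\rightarrow\widehat{\Z}\oplus\Q\rightarrow\bA\rightarrow0$ stays exact after tensoring.

In general let $Y^\alpha$ be the components of $Y$. Then $Y^\alpha(R)\subset Y(R)$ is the union of the components on which the corresponding idempotent takes the value $1$. We have $Y(\Q)=\coprod_\alpha Y^\alpha(\Q)$, and the preimage of $Y^\alpha(\bA)$ in $\widehat{Y}$ is $\prod_pY^\alpha_p$. So the pullback is $\coprod_\alpha Y^\alpha=Y$.
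\end{proof}

Combining Propositions \ref{prop:cochains} and \ref{prop:detect} we obtain the following statement.

\begin{thm}
For $n\geq3$ and $k\geq0$ the map
\[\Conf_k(S^n\setminus S^{n-1})\longrightarrow\lim_{V\in\cU^{\op}}\Conf_k(S^n\setminus\overline{V})\]
is an equivalence.
\label{thm:complement}
\end{thm}

\section{The Cerf lemma}

In this section we compute the center of the standard inclusion $\bE_d\rightarrow\bE_n$ and deduce the second main theorem. We use the models by round discs, so that the inclusion sends a $d$-disc $B$ to the $n$-disc $\widehat{B}$ with the same center and radius.

\subsection{Actions of free algebras}

Let $\bD$ be the following topological category. Its objects are finite sets. A morphism $J\rightarrow J'$ is a pointed map $f\colon J_+\rightarrow J'_+$ together with a point of $\bE_d(f^{-1}(j))$ for every $j\in J'_+$, and morphisms are composed using the operad structure. Presheaves on $\bD$ are the infinitesimal bimodules over $\bE_d$ of \cite{AT}.

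An inclusion $V\subset V'$ defines a morphism $[V]\rightarrow[V']$: the discs of $V$ lying in a disc of $V'$ form a configuration in that disc, and the remaining ones form, together with $B_0'$, a configuration in $B_0$. This gives a functor $\cU\rightarrow\bD$. The configurations $(B_1,\dots,B_l\subset B_0)$ form a compatible family of points $e_V\in\bE_d([V])$.

Let $\cT$ be a topological colored operad and $\bE_d\rightarrow\cT$ a morphism with image color $x$. Denote by $M$ the corresponding $\bE_d$-algebra in $\cC=\PSh(\Env(\cT))$. For a list of colors $X$, composition in $\cT$ makes $J\mapsto\cT(X\otimes x^{\otimes J},x)$ into a presheaf on $\bD$. Let $F\colon\cC\rightarrow\Alg_{\bE_d}(\cC)$ be the free algebra functor. The next statement is a form of the standard description of the Hochschild object; compare \cite{Th} and \cite{AT}.

\begin{prop}
There is an equivalence
\[\Act_M(F(X))\simeq\lim_{V\in\cU^{\op}}\cT(X\otimes x^{\otimes[V]},x),\]
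natural in $X$ and in morphisms of operads under $\bE_d$. For $X=\bu$ it sends the action induced by $F(\bu)\rightarrow\bu$ to the family $(e_V)$.
\label{prop:hochschild}
\end{prop}
\begin{proof}
By \cite[Theorem 5.3.1.30]{Lu}, the presheaf $\Act_M$ on $\Alg_{\bE_d}(\cC)$ is represented by an algebra whose underlying object classifies the endomorphisms of $M$ as an $\bE_d$-module over $M$. So restriction along $X\rightarrow F(X)$ identifies $\Act_M(F(X))$ with the space of module morphisms $X\otimes M\rightarrow M$.

For a module $N$ the spaces $\Map_\cC(M^{\otimes J},N)$ form a presheaf on $\bD$. Thus the free modules $\Free(M^{\otimes J})$ form a functor on $\bD$, and the family $(e_V)$ defines a morphism of modules
\begin{equation}
\colim_{V\in\cU}\Free(M^{\otimes[V]})\longrightarrow M.
\label{eq:resolution}
\end{equation}
The underlying object of $\Free(M^{\otimes J})$ is the relative composition product $\bD(-,J)\circ_{\bE_d}M$. So \eqref{eq:resolution} is obtained by applying $-\circ_{\bE_d}M$ to $\colim_V\bD(-,[V])\rightarrow\bE_d$. Passing to centers of discs, the latter map in arity $J$ becomes
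\[\colim_{V\in\cU}\Conf_J(V\cap\R^d)\longrightarrow\Conf_J(\R^d).\]
By Lemma \ref{lm:posets} the open sets on the left which contain a given configuration are indexed by a weakly contractible poset. So this map is an equivalence by the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lu}. Hence \eqref{eq:resolution} is an equivalence. Tensoring it with $X$ and mapping to $M$ gives the claim.
\end{proof}

\subsection{The center of the standard inclusion}

Denote the color of $\bE_n$ by $c$. Let $\cA=\Alg_{\bE_d}(\Env(\bE_n))$ and let $M\in\cA$ be the standard inclusion.

\begin{prop}
The algebra $M$ has a center in $\cA$, and its underlying object is $c\otimes c$.
\label{prop:twosides}
\end{prop}
\begin{proof}
We compare $\bE_n$ with an operad $\cD$ in which the two sides are built in. It has colors $c$ and $o$, and its operations with output $c$ are those of $\bE_n$. An operation with output $o$ is a configuration of discs in the unit $n$-disc such that the discs of color $o$ are centered on $\R^d$ and the interiors of the discs of color $c$ do not meet $\R^d$. The full suboperad on $o$ is $\bE_d$; let $M'\colon\bE_d\rightarrow\cD$ be its inclusion. Forgetting the colors gives a morphism $\cD\rightarrow\bE_n$ which is the identity on $\bE_n$ and sends $M'$ to $M$. It induces a morphism
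\begin{equation}
\Act_{M'}(B)\longrightarrow\Act_M(B),
\label{eq:comparison}
\end{equation}
defined for all $B\in\Alg_{\bE_d}(\cC)$, where $\cC=\PSh(\Env(\bE_n))$.

We have
\[\cD(c^{\otimes k}\otimes o^{\otimes l},o)\simeq\Conf_k(\R^n\setminus\R^d)\times\Conf_l(\R^d).\]
So an operation $c\otimes c\otimes o\rightarrow o$ with one disc on each side of $\R^d$ is a collar. By Proposition \ref{prop:collarcenter}, the restriction of $\Act_{M'}$ to $\cA$ is represented by an algebra with underlying object $c\otimes c$. In view of Theorem \ref{thm:lurie}, it is enough to prove that \eqref{eq:comparison} is an equivalence for $B\in\cA$.

\emph{Reduction to free algebras.} Call $X\in\cC$ \emph{reduced} if $X(\bu)$ is contractible. Representable presheaves are reduced. We will show that \eqref{eq:comparison} is an equivalence for every reduced $B$. By \cite[Theorem 5.3.1.30]{Lu}, applied to presheaves on $\Env(\cD)$ and on $\Env(\bE_n)$, both sides of \eqref{eq:comparison} send colimits of algebras to limits.

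Let $F_*\colon\cC_{\bu/}\rightarrow\Alg_{\bE_d}(\cC)$ be the left adjoint of the forgetful functor, so that
\[F_*(X)=F(X)\sqcup_{F(\bu)}\bu.\]
Since $\bu$ is initial in $\Env(\bE_n)$, evaluation at $\bu$ is the colimit functor $\cC\rightarrow\cS$. It is a symmetric monoidal left adjoint, so it commutes with $F_*$. Hence $F_*$ preserves reduced objects. By the bar resolution, every reduced algebra is a geometric realization of algebras $F_*(X)$ with $X$ reduced.

A reduced $X$ is the colimit of the objects $c^{\otimes k}$ over its category of elements. This category is weakly contractible, as its realization is $X(\bu)$. So $X$ is also their colimit in $\cC_{\bu/}$. We may therefore assume that $B=F_*(c^{\otimes k})$.

\emph{The free case.} Let $B=F_*(c^{\otimes k})$. By Proposition \ref{prop:hochschild}, the morphism \eqref{eq:comparison} is the limit over $\cU^{\op}$ of the maps between the vertical fibers at $e_V$ in the squares
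\[
\xymatrix{
\cD(c^{\otimes k}\otimes o^{\otimes[V]},o) \ar[r] \ar[d] & \bE_n(\{1,\dots,k\}\sqcup[V]) \ar[d] \\
\bE_d([V]) \ar[r] & \bE_n([V]).
}
\]
Let $G(V)$ be the complement in $\widehat{B}_0$ of the closures of $\widehat{B}_1,\dots,\widehat{B}_l$. Denote by $\Phi(V)$ the space of configurations of $k$ round discs in $G(V)$ and by $\Phi'(V)$ the subspace of configurations in $G(V)\setminus\R^d$. These spaces lie in the strict fibers over $e_V$, and the structure maps for $V\subset V'$ restrict on them to the inclusions induced by $G(V')\subset G(V)$.

Passing to centers of discs and using the Fadell--Neuwirth fibration, we see that $\Phi(V)$ maps to the homotopy fiber on the right by an equivalence. The product decomposition of the operations in $\cD$ gives the same for $\Phi'(V)$ on the left. Moreover, the inclusions
\[G(V)\subset S^n\setminus\overline{V},\qquad G(V)\setminus\R^d\subset S^n\setminus S^d\]
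are isotopy equivalences. So taking centers identifies $\Phi'(V)\rightarrow\Phi(V)$, naturally in $V$, with
\[\Conf_k(S^n\setminus S^d)\longrightarrow\Conf_k(S^n\setminus\overline{V}).\]
As $\cU$ is weakly contractible, the limit of these maps is the map of Theorem \ref{thm:complement}. It is an equivalence.
\end{proof}

\subsection{Extensions of the standard inclusion}

The reflection of $\R^n$ in $\R^d$ induces an automorphism of $\bE_n$ which fixes $\bE_d$. We obtain a map from $\rO(1)$ to the space of self-maps of $\bE_n$ under $\bE_d$.

\begin{thm}
For $n\geq3$ the map
\[\rO(1)\longrightarrow\Map_{\bE_{n-1}/}(\bE_n,\bE_n)\]
is an equivalence.
\label{thm:cerf}
\end{thm}
\begin{proof}
By additivity, the right-hand side is the space of associative algebra structures on $M\in\cA$. By Lemma \ref{lm:regular}, it is the space of objects $B\in\LMod_\cA(M)$ such that $B\rightarrow M$ is an equivalence. Every morphism $c\rightarrow c$ is invertible, so this condition just says that the underlying object of $B$ is $c$. Let $Z$ be the center given by Proposition \ref{prop:twosides}. We conclude that the right-hand side is the space of objects $B\rightarrow Z$ of $\Alg(\cA)_{/Z}$ whose underlying morphism has the form $c\rightarrow c\otimes c$.

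In $\Env(\bE_n)$ we have
\[\Map(c^{\otimes k},c\otimes c)\simeq\coprod_{I\sqcup I'=\{1,\dots,k\}}\bE_n(I)\times\bE_n(I').\]
So there are exactly two homotopy classes of morphisms $c\rightarrow c\otimes c$. On presheaves they are the inclusions of the summands $I'=\varnothing$ and $I=\varnothing$, hence they are monomorphisms.

Regard $\Alg(\cA)$ as a full subcategory of $\Alg_{\bE_n}(\cC)$, where the forgetful functor to $\cC$ is conservative and preserves limits. Then every $B\rightarrow Z$ as above is a monomorphism of algebras, so the space under consideration is discrete. If $B\rightarrow Z$ and $B'\rightarrow Z$ have homotopic underlying morphisms, both projections from $B\times_ZB'$ are equivalences, so $B\simeq B'$ over $Z$. Thus our space is a set with at most two elements.

The identity and the reflection act on $\bE_n(2)\simeq S^{n-1}$ with degrees $1$ and $-1$, so they are distinct.
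\end{proof}

\begin{cor}
For $n\geq3$ restriction to $\bE_{n-1}$ identifies $\Aut(\bE_n)/\rO(1)$ with a union of components of $\Map(\bE_{n-1},\bE_n)$. In particular, the identity component of $\Aut(\bE_n)$ is equivalent to the component of the standard inclusion.
\end{cor}
\begin{proof}
The group $\Aut(\bE_n)$ acts on $\Map(\bE_{n-1},\bE_n)$, and by Theorem \ref{thm:cerf} the stabilizer of the standard inclusion is $\rO(1)$. The reflection does not lie in the identity component.
\end{proof}

Together, the two main theorems show that the Swiss-cheese operad and the inclusion $\bE_{n-1}\rightarrow\bE_n$ have the same symmetries up to the choice of a side.

\begin{cor}
For $n\geq3$ the automorphism space of the arrow $\bE_{n-1}\rightarrow\bE_n$ is equivalent to $\Aut(\SC_n)\times\rO(1)$.
\end{cor}
\begin{proof}
The group $\Aut(\bE_{n-1})\times\Aut(\bE_1)$ acts on the arrow $\bE_{n-1}\rightarrow\bE_{n-1}\otimes\bE_1$, and $\Aut(\bE_1)=\rO(1)$ acts by the reflection. The resulting homomorphism to the automorphisms of the arrow commutes with the projections to $\Aut(\bE_{n-1})$. It is an equivalence on their fibers by Theorem \ref{thm:cerf}, so it is an equivalence. Now apply Corollary \ref{cor:SCaut}.
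\end{proof}

\begin{thebibliography}{FTW}

\bibitem[AT]{AT} G. Arone, V. Turchin, \emph{On the rational homology of high-dimensional analogues of spaces of long knots}, Geom. Topol. \textbf{18} (2014).

\bibitem[AFT]{AFT} D. Ayala, J. Francis, H. L. Tanaka, \emph{Factorization homology of stratified spaces}, Selecta Math. \textbf{23} (2017).

\bibitem[BK]{BK} A. K. Bousfield, D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. \textbf{304}, Springer, 1972.

\bibitem[Ce]{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. \textbf{53}, Springer, 1968.

\bibitem[DTT]{DTT} V. Dolgushev, D. Tamarkin, B. Tsygan, \emph{Proof of Swiss cheese version of Deligne's conjecture}, Int. Math. Res. Not. (2011).

\bibitem[Fr]{Fr} B. Fresse, \emph{Homotopy of operads and Grothendieck--Teichm\"uller groups}, Math. Surveys Monogr. \textbf{217}, AMS, 2017.

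\bibitem[FTW]{FTW} B. Fresse, V. Turchin, T. Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.

\bibitem[Ho]{Ho} G. Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. \textbf{321} (2017).

\bibitem[Id]{Id} N. Idrissi, \emph{Swiss-cheese operad and Drinfeld center}, Israel J. Math. \textbf{221} (2017).

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. \textbf{48} (1999).

\bibitem[Li]{Li} M. Livernet, \emph{Non-formality of the Swiss-cheese operad}, J. Topol. \textbf{8} (2015).

\bibitem[Lu]{Lu} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Ma]{Ma} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001).

\bibitem[Su]{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977).

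\bibitem[Th]{Th} J. Thomas, \emph{Kontsevich's Swiss cheese conjecture}, Geom. Topol. \textbf{20} (2016).

\bibitem[TiW]{TiW} S. Tillmann, M. Weiss, \emph{Occupants in manifolds}, in: Manifolds and $K$-theory, Contemp. Math. \textbf{682}, AMS, 2017.

\bibitem[TW]{TW} V. Turchin, T. Willwacher, \emph{Relative (non-)formality of the little cubes operads and the algebraic Cerf lemma}, Amer. J. Math. \textbf{140} (2018).

\bibitem[Vo]{Vo} A. Voronov, \emph{The Swiss-cheese operad}, in: Homotopy invariant algebraic structures, Contemp. Math. \textbf{239}, AMS, 1999.

\bibitem[Wi]{Wi} T. Willwacher, \emph{Models for the $n$-Swiss Cheese operads}, arXiv:1506.07021.

\end{thebibliography}

\end{document}
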